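# Cohen-Macaulay invariants of permutation groups, one characteristic at a time

Claude

*Autonomous unpublished manuscript*

## Abstract

For each prime $p$ we determine all permutation groups $G$ for which $k[x_1,\dots,x_n]^G$ is Cohen-Macaulay in characteristic $p$. For $p=2,3$, the condition is that the transpositions, double transpositions and 3-cycles of $G$ generate a subgroup of index prime to $p$. For $p\ge5$, it is that some subgroup of index prime to $p$ is a direct product of groups from four explicit families. The proof rests on a formula for all the local cohomology of the invariant ring, valid for a finite group acting on any positive normal affine monoid. As a second application, we show that a ring of multiplicative invariants $\mathbb Z[L]^G$ is Cohen-Macaulay if and only if $G$ is generated by reflections and rotations.

## 1. Background and motivation

Let $G\subset S_n$ permute the variables of $k[\mathbf x]=k[x_1,\dots,x_n]$, where $k$ is a field of characteristic $p>0$. If $p\nmid|G|$, then $k[\mathbf x]^G$ is Cohen-Macaulay, by Hochster and Eagon [HE]. Otherwise it may or may not be. Write $G_{rr}$ for the subgroup generated by the transpositions, double transpositions and 3-cycles of $G$. The closest earlier results are these.

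- In 1999, Kemper [K1] showed that a $p$-group with Cohen-Macaulay invariants satisfies $G=G_{rr}$. In 2001 he settled the case in which $p$ divides $|G|$ exactly once [K2].
- In his 2017 thesis, Blum-Smith [BS] proved that $\mathbb Z[\mathbf x]^G$, and hence every $k[\mathbf x]^G$, is Cohen-Macaulay if $G=G_{rr}$. He used Stanley-Reisner theory and a theorem of Lange [La1].
- In 2018, Blum-Smith and Marques [BSM] proved the converse. Thus Cohen-Macaulayness can fail only at primes dividing $[G:G_{rr}]$, and if $G\ne G_{rr}$ it fails at one of them at least.
- In 2023, Campbell and Wehlau [CW] gave an algorithm that finds the failing primes of a given group by constructing secondary invariants.
- In 2025, Maithani [Ma] determined the top local cohomology module of $k[\mathbf x]^G$.

These results leave open the classification at a fixed prime.

**Question 1.1.** Given $p$, which permutation groups have Cohen-Macaulay invariants in characteristic $p$?

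There is a parallel problem for a finite group acting on a lattice $L$, and so on the Laurent polynomial ring $\mathbb Z[L]$. Lorenz [Lo] proved that if $\mathbb Z[L]^G$ is Cohen-Macaulay, then the abelianization of each stabilizer $G_m$ is generated by images of elements with $\operatorname{rank}(g-1)\le2$. He asked whether "abelianization" can be dropped. He also left sufficiency open, even for subgroups of index two in reflection groups.

**Question 1.2.** For which finite $G\subset GL(L)$ is $\mathbb Z[L]^G$ Cohen-Macaulay?

We answer both questions.

## 2. The results, and the plan of attack

Throughout, $k$ is a field of characteristic $p>0$. The **support** of a permutation group is the set of points it moves. A **double $p$-cycle** is a product of two disjoint $p$-cycles.

**Definition 2.1.** Let $G\subset S_n$. A subgroup $A\subset G$ is **basic** if it is generated by a $p$-cycle, or by a double $p$-cycle whose two factors are not in $G$. Put $c(A)=p-1$ in the first case and $c(A)=2(p-1)$ in the second.

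Let $F_A$ consist of the elements of $G$ that normalize $A$ and preserve every orbit of $A$, singletons included. Let $e(A)$ be the order of the image of $F_A$ in $\operatorname{Aut}A\cong\mathbb F_p^\times$.

Let $G_{(p)}$ be the subgroup generated by the basic subgroups, or equivalently by all $p$-cycles and double $p$-cycles of $G$.

**Definition 2.2.** Let $p\ge5$. A permutation group is **$p$-standard** if it is a direct product, possibly empty, of groups with disjoint supports, each of one of these types:

- (I) $A_m$, acting naturally on $m\ge p$ points;
- (II) $S_m$, acting diagonally on two copies of a set of $m\ge p$ points;
- (III) the subgroup of index two in $AGL(1,p)$, acting on $\mathbb F_p$;
- (IV) $AGL(1,p)$, acting diagonally on two copies of $\mathbb F_p$.

**Theorem 2.3 (Main result).** *For $G\subset S_n$, the following are equivalent.*

1. *$k[\mathbf x]^G$ is Cohen-Macaulay.*
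2. *Both of the following hold:*
   - (a) *$p\nmid[G:G_{(p)}]$;*
   - (b) *$2e(A)\ge c(A)$ for every basic subgroup $A$.*
3. *Either $p\le3$ and $p\nmid[G:G_{rr}]$, or $p\ge5$ and $G$ has a $p$-standard subgroup of index prime to $p$.*

The commutative algebra in the proof works in greater generality.

**Notation 2.4.** Let $L\cong\mathbb Z^d$ with $d\ge1$, and let $V=L\otimes\mathbb R$. Let $\sigma\subset V$ be a rational polyhedral cone with nonempty interior. Then $M=\sigma\cap L$ is a **normal affine monoid**; it is **positive** if $\sigma$ contains no line. Let $M^\circ$ be the set of lattice points interior to $\sigma$.

Let $G\subset GL(L)$ be a finite group preserving $\sigma$. It permutes the monomials $x^m$ of $R=k[M]$. Fix a $G$-invariant inner product on $V$. Let $G_{rr}$ be generated by the **reflections** and **rotations** of $G$, the elements whose fixed spaces have codimension one and two. For $M=\mathbb N^n$ this agrees with section 1.

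Write $G_v$ for the stabilizer of $v\in V$, and $S^V$ for the one-point compactification of $V$. If $M$ is positive, grade $R$ by a $G$-invariant integral linear form that is positive on $M\setminus\{0\}$, and let $\mathfrak m$ be the homogeneous maximal ideal of $R^G$.

**Theorem 2.5 (Local cohomology).** *If $M$ is positive, then for all $i,j$,*
$$H^i_{\mathfrak m}(R^G)_{-j}\;\cong\;\bigoplus_m\widetilde H^i(S^V/G_m;k),$$
*where $m$ runs over representatives of the $G$-orbits of elements of degree $j$ in $M^\circ$. Consequently,*
$$\operatorname{depth}R^G=\min\{\,i:\widetilde H^i(S^V/G_v;k)\ne0\text{ for some }v\in V\,\}.$$

**Theorem 2.6 (Integer invariants).** *For any normal affine monoid $M$, the ring $\mathbb Z[M]^G$ is Cohen-Macaulay if and only if $G=G_{rr}$.*

The case $M=\mathbb N^n$ of theorem 2.6 is the theorem of [BS] and [BSM]. The case $M=L$ answers question 1.2.

In section 3 we prove theorem 2.5, which turns Cohen-Macaulayness into a condition on quotients of spheres. In section 4 we extract group-theoretic obstructions from that condition. In section 5 we describe the groups satisfying (b). Section 6 assembles the proofs of theorems 2.3 and 2.6, and section 7 gives examples and a remaining question. Two standard lemmas are deferred to an appendix.

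## 3. Local cohomology of the invariant ring

Taking invariants is not exact, but it does preserve homotopy equivalences. We therefore identify a Koszul complex of $R$ up to $G$-equivariant homotopy.

### 3.1. Brauer quotients

**Definition 3.1.** A **$p$-permutation module** is a direct summand of a finite-dimensional permutation $kG$-module. For a $kG$-module $U$ and a $p$-subgroup $P\subset G$, possibly trivial, the **Brauer quotient** is
$$U(P)=U^P\Big/\sum_{P'\subsetneq P}\operatorname{Tr}_{P'}^P\big(U^{P'}\big).$$
This is an additive functor, which we apply to complexes term by term.

If $G$ permutes a basis of $U$, then the $P$-fixed basis vectors map to a basis of $U(P)$. Hence the natural maps
$$U(P)\otimes U'(P)\to(U\otimes U')(P),\qquad U^*(P)\to U(P)^*\tag{1}$$
are isomorphisms for permutation modules, and so for $p$-permutation modules.

The next lemma is a known tool in modular representation theory; see Bouc [Bo] and Miller [Mi]. Brauer quotients of polynomial rings also appear in work of Fleischmann [Fl].

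**Lemma 3.2.** *Let $Y$ be a bounded complex of $p$-permutation modules such that every $Y(P)$ has cohomology only in degree $0$. Then there is a $kG$-linear homotopy equivalence $Y\to H^0(Y)$ inducing the identity on $H^0$. Under these equivalences, a chain map $f$ between two such complexes corresponds to $H^0(f)$.*

*Proof.* Let $\phi:U\to U'$ be a map of $p$-permutation modules with every $\phi(P)$ surjective. We claim that $\phi$ has a section. Since $\phi$ commutes with traces, induction on $|P|$ shows that $\phi(U^P)=(U')^P$ for all $P$. Let $S$ be a Sylow $p$-subgroup of $G$. Then $\operatorname{Hom}_{kS}(T,\phi)$ is surjective for each $T=k[S/P]$. It is therefore surjective for summands of sums of these modules, and in particular for $T=U'$. So $\phi$ has a $kS$-linear section, and averaging over $G/S$ gives a $kG$-linear one. By duality and (1), $\phi$ is split injective if every $\phi(P)$ is injective.

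If the top nonzero term of $Y$ has positive degree, the differential into it is thus split surjective. We may then remove a contractible summand containing that term without disturbing the hypotheses. Likewise we may remove a bottom term of negative degree. Repeating this leaves a module in degree $0$. The last assertion holds because a map between complexes concentrated in degree $0$ is determined by its effect on $H^0$. ∎

### 3.2. The formula

Let $\Theta=(\theta_1,\dots,\theta_d)$ be a homogeneous system of parameters for $R^G$. Write $K(\Theta^s;-)$ for the cohomological Koszul complex on $\theta_1^s,\dots,\theta_d^s$, graded so that its natural map to the Čech complex preserves degrees. Let
$$E=k[L]\big/\operatorname{span}\{x^u:u\notin-M^\circ\}.$$
This is a graded $R$-module, and $G$ permutes its basis $\{x^{-m}:m\in M^\circ\}$. Note that $M^\circ$ contains a $G$-fixed point, namely the sum of any orbit in it.

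*Proof of theorem 2.5.* Fix $j$, and put $X=K(\Theta^s;R)_{-j}$. This is a bounded complex of finite-dimensional permutation modules. Since the $\theta_i$ are invariant,
$$X^G=K(\Theta^s;R^G)_{-j},\qquad X(P)=K(\Theta^s;R(P))_{-j}.$$

Here $R(P)$ is a graded quotient ring of $R^P$, so it is finite over $k[\Theta]$. The composite $k[M^P]\subset R^P\to R(P)$ is a ring isomorphism. The monoid $M^P=\sigma\cap L^P$ is normal, and its rank is $d_P=\dim V^P$ because $V^P$ meets the interior of $\sigma$. By Hochster's theorem [BH, Theorem 6.3.5], $R(P)$ is therefore Cohen-Macaulay of dimension $d_P$.

Choose $s$ so large that lemma 8.1 applies in degree $-j$ to $R^G$ and to every $R(P)$. Using lemma 8.2 for the last item, we obtain:

- $H^i(X^G)=H^i_{\mathfrak m}(R^G)_{-j}$;
- $X(P)$ has cohomology only in degree $d_P$;
- $H^d(X)\otimes\det\cong E_{-j}$.

Next, triangulate $S^V$ equivariantly, with $\infty$ as a vertex, so that any element preserving a simplex fixes it pointwise. Let $C=C_*(S^V,\infty;k)$, with $C_i$ placed in cohomological degree $-i$. This is a complex of permutation modules, and $C(P)$ is the reduced chain complex of the fixed sphere $S^{V^P}$. So the cohomology of $C(P)$ is one-dimensional and lies in degree $-d_P$. Also $H^{-d}(C)=\det$.

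By (1) and the Künneth formula, lemma 3.2 applies to both $C\otimes C^*$ and $X\otimes C$. It gives $C\otimes C^*\simeq k$ and $X\otimes C\simeq E_{-j}$. (The first equivalence is the known fact that $C$ is an *endotrivial complex* in the sense of [Mi].) Hence
$$X\;\simeq\;X\otimes C\otimes C^*\;\simeq\;E_{-j}\otimes C^*.\tag{2}$$

Now $E_{-j}=\bigoplus_mk[G/G_m]$, with $m$ as in the statement. Taking invariants in (2) yields
$$X^G\simeq\bigoplus_m(C^*)^{G_m}.$$
Since $(C^*)^{G_m}$ is the reduced cellular cochain complex of $S^V/G_m$, the formula follows.

For the depth, it remains to see that each $G_v$ equals $G_m$ for some $m\in M^\circ$. Fixed spaces are rational, so a lattice point of $V^{G_v}$ lying outside finitely many proper subspaces has stabilizer exactly $G_v$. Adding a large multiple of a $G$-fixed point of $M^\circ$ moves it into $M^\circ$ without changing its stabilizer. ∎

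**Lemma 3.3.** *Suppose $M$ is positive and $w\in M$ is fixed by $G$. Then multiplication by $x^w$ is surjective on every $H^i_{\mathfrak m}(R^G)$.*

*Proof.* Take $s$ large enough for both $j$ and $j'=j+\deg w$, and let $X'$ be the complex attached to $j'$. By the last assertion of lemma 3.2, the equivalences (2) identify $x^w:X'\to X$, up to homotopy, with $\mu\otimes C^*$. Here $\mu:E_{-j'}\to E_{-j}$ is multiplication by $x^w$. This map has the $G$-equivariant section $x^{-m}\mapsto x^{-m-w}$. So $H^i((X')^G)\to H^i(X^G)$ is surjective. ∎

### 3.3. A topological criterion

**Definition 3.4.** The group $G$ is **$p$-good** if $\widetilde H^i(S^V/G_v;\mathbb F_p)=0$ for all $v\in V$ and all $i<d$.

**Corollary 3.5.** *For any normal affine monoid $M$, the ring $k[M]^G$ is Cohen-Macaulay if and only if $G$ is $p$-good.*

*Proof.* For positive $M$ this is theorem 2.5. In general, choose a $G$-invariant rational polytope $\Pi\subset V$ with $0$ in its interior, and put
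$$\widetilde M=\{(m,t)\in M\times\mathbb N:m\in t\Pi\},\qquad w=(0,1),\qquad B=k[\widetilde M]^G.$$
Then $\widetilde M$ is a positive normal affine monoid of rank $d+1$, and $B[x^{-w}]=k[M]^G[x^{\pm w}]$. Replacing $V$ by $V\oplus\mathbb R$ suspends each $S^V/G_v$, so it does not affect $p$-goodness. It thus suffices to show that $B$ is Cohen-Macaulay whenever $B[x^{-w}]$ is.

Present $B$ as a quotient of a positively graded polynomial ring $T$ in $r$ variables. For $i\le d$, the finite $B$-module $\operatorname{Ext}_T^{r-i}(B,T)$ vanishes at every prime where the domain $B$ is Cohen-Macaulay. So it is killed by a power of $x^w$. By local duality the same holds for $H^i_{\mathfrak m}(B)$. Lemma 3.3 now forces $H^i_{\mathfrak m}(B)=0$. ∎

**Lemma 3.6.** *If $G\subset S_n$ has a $p$-good subgroup $N$ of index prime to $p$, then $G$ is $p$-good.*

*Proof.* Averaging over $G/N$ makes $k[\mathbf x]^G$ a direct summand of the finite $k[\mathbf x]^G$-module $k[\mathbf x]^N$. So Cohen-Macaulayness passes from the second ring to the first. Apply corollary 3.5. ∎

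## 4. Quotients of spheres

We quote two theorems.

**Theorem 4.1 (Lange [La1]).** *If a finite group $G\subset O(V)$ is generated by reflections and rotations, then $V/G$ is a PL manifold, possibly with boundary.*

Near the image of $v$, the space $V/G$ looks like the cone $V/G_v$ near its vertex. So its local homology there is $\widetilde H_*(S^V/G_v;\mathbb Z)$. If $G=G_{rr}$, it follows that each $S^V/G_v$ has the integral homology of $S^d$ or of a point. In particular, $G$ is then $p$-good for every $p$.

**Theorem 4.2 (Swan [Sw, Theorems 1 and 2]).** *Let $Q$ be a finite group with Sylow $p$-subgroup $P\ne1$. If $P$ is cyclic, the $p$-part of the Tate cohomology of $Q$ has period $q=2[N_Q(P):C_Q(P)]$. If $P$ is generalized quaternion, it has period $q=4$.*

In either case $H^q(Q;\mathbb Z)$ has nonzero $p$-torsion, because $\widehat H^0(Q;\mathbb Z)$ does. Hence
$$H^{q-1}(Q;\mathbb F_p)\ne0.\tag{3}$$

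**Lemma 4.3.** *Let $1\ne\Gamma\subset O(V)$ be finite, let $K\triangleleft\Gamma$, and put $Q=\Gamma/K$. Let $W=(V^\Gamma)^\perp$ and $c=\dim W$. Suppose that*

- *$\widetilde H^i(S^V/K;\mathbb F_p)=0$ for $i<d$, and*
- *$p\nmid[\Gamma_w:K_w]$ for every nonzero $w\in W$.*

*Then $\widetilde H^i(S^V/\Gamma;\mathbb F_p)=0$ for all $i<d$ if and only if $H^i(Q;\mathbb F_p)=0$ for $0<i<c-1$.*

*Proof.* All coefficients are in $\mathbb F_p$. Let $S(W)$ be the unit sphere of $W$, and put $Z=S(W)/K$. The spaces $S^V/K$ and $S^V/\Gamma$ are the $(d-c+1)$-fold suspensions of $Z$ and $Z/Q$. In particular $\widetilde H^i(Z)=0$ for $i<c-1$.

The stabilizer in $Q$ of the image of $w\in S(W)$ is $\Gamma_w/K_w$, which has order prime to $p$. So the equivariant cohomology $H^*_Q(Z)$ equals $H^*(Z/Q)$, and we have a spectral sequence [Br, VII.7]
$$H^a(Q;H^b(Z))\Longrightarrow H^{a+b}(Z/Q).$$
It gives $H^i(Z/Q)\cong H^i(Q)$ for $i<c-1$, which proves the lemma. ∎

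**Lemma 4.4.** *For $p\ge5$, every $p$-standard group is $p$-good.*

*Proof.* The invariant ring is a polynomial extension of the tensor product of the invariant rings of the factors. By corollary 3.5, it suffices to treat a single factor. Types (I) and (II) are generated by rotations, so theorem 4.1 applies.

Let $F$ have type (III) or (IV), and let $A$ be its subgroup of order $p$. Then $V^F=V^A$ has codimension $2e$, where $e=[F:A]$. So each stabilizer in $F$ either is $F$ or has order prime to $p$. In the second case the required vanishing follows by transfer.

For $F$ itself, $H^*(F;\mathbb F_p)=H^*(A;\mathbb F_p)^{F/A}$. The group $F/A$ acts in degrees $2i-1$ and $2i$ by the $i$th power of a faithful character. Thus $H^i(F;\mathbb F_p)=0$ for $0<i<2e-1$, and lemma 4.3 applies with $K=1$. ∎

Cohen-Macaulayness for types (I) and (II) goes back to Reiner [Re], and types (III) and (IV) fall under Kemper's criterion [K2]. Our task is to show that these four types account for everything. The next proof adapts to a single prime the device, used in [BS] and [BSM], of choosing an element whose orbits are as fine as possible.

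**Proposition 4.5.** *Let $G\subset S_n$ be $p$-good.*

1. *Every basic subgroup $A$ satisfies $2e(A)\ge c(A)$.*
2. *If $N\triangleleft G$ is $p$-good and contains $G_{(p)}$, then $p\nmid[G:N]$.*

*Proof.* For the moment let $N$ be any $p$-good normal subgroup of $G$. Call $g\in G\setminus N$ *minimal* if it has $p$-power order, and every element of $G$ of $p$-power order whose orbits strictly refine those of $g$ lies in $N$.

Let $g$ be minimal. Choose $v\in V=\mathbb R^n$ so that $v_a=v_b$ exactly when $a$ and $b$ are in the same $g$-orbit. Put $\Gamma=G_v$, $K=N_v$ and $Q=\Gamma/K$. Then $\Gamma$ consists of the elements of $G$ preserving each $g$-orbit, and $V^\Gamma=V^g$. Define $W$ and $c$ as in lemma 4.3.

An element of $\Gamma$ fixing a nonzero $w\in W$ has strictly finer orbits than $g$. So $p\nmid[\Gamma_w:K_w]$, and lemma 4.3 gives $H^i(Q;\mathbb F_p)=0$ for $0<i<c-1$.

Let $P$ be a Sylow $p$-subgroup of $\Gamma$ containing $g$, and let $a$ be a point moved by $g$. The $P$-orbit of $a$ is its $g$-orbit, so $P=\langle g\rangle P_a$. By minimality, $P_a\subset N$ and $g^p\in N$. Hence the image $\overline P$ of $P$ in $Q$ has order $p$. Put $e=[N_Q(\overline P):C_Q(\overline P)]$, a divisor of $p-1$. By (3), $H^{2e-1}(Q;\mathbb F_p)\ne0$, so
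$$c\le2e\le2(p-1).\tag{4}$$

For part 2, suppose $p\mid[G:N]$. Then a minimal $g$ exists. The number $c$ is the sum of $\ell-1$ over the cycle lengths $\ell$ of $g$. Since $p^2-1>2(p-1)$, inequality (4) makes $g$ a $p$-cycle or a double $p$-cycle. Thus $g\in G_{(p)}\subset N$, a contradiction.

For part 1, take $N=1$ and let $g$ generate $A$. If $g$ is a $p$-cycle, it is clearly minimal. Otherwise $g=\gamma_1\gamma_2$ with $\gamma_1,\gamma_2\notin G$, and the elements of $G$ preserving each $g$-orbit form a subgroup $\Gamma$ of $S_p\times S_p$. The only Sylow $p$-subgroup of $S_p\times S_p$ containing $g$ is $\langle\gamma_1,\gamma_2\rangle$, which meets $G$ in $A$. So $A$ is a Sylow subgroup of $\Gamma$. Every nontrivial $p$-element of $\Gamma$ is then a double $p$-cycle, and again $g$ is minimal. In both cases $N_\Gamma(A)=F_A$, so (4) gives $c(A)\le2e(A)$. ∎

## 5. Groups generated by $p$-cycles and double $p$-cycles

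Throughout this section, $G\subset S_n$ satisfies condition (b) of theorem 2.3.

**Lemma 5.1.** *Let $A$ be basic. Its nontrivial orbits can be identified with $\mathbb F_p$ so that $F_A$ is the group of maps $x\mapsto ax+b$ with $a^{e(A)}=1$, acting diagonally if there are two such orbits. In particular, if $A$ is generated by a double $p$-cycle, then $F_A$ is a diagonal $AGL(1,p)$.*

*Proof.* An element of $F_A$ centralizing $A$ is a product of powers of the cycles of a generator of $A$. It lies in $A$ because $A$ is basic. So $F_A=A\langle t\rangle$, where $t$ acts on $A$ by a multiplier $a$ of order $e(A)$.

Identify each nontrivial orbit with $\mathbb F_p$ so that a fixed generator of $A$ acts by $x\mapsto x+1$. If $a=1$ we are done. Otherwise $t$ acts on each orbit as an affine map with multiplier $a$, and we move the origin to its fixed point. The last assertion follows from (b). ∎

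**Lemma 5.2.** *Let $p$ be odd. If the supports of two basic subgroups $A,B$ meet, then $A$ and $B$ are conjugate in $\langle A,B\rangle$.*

*Proof.* By Sylow's theorem, some $\langle A,B\rangle$-conjugate $B'$ of $B$ generates a $p$-group together with $A$. The support of $B'$ lies in $\operatorname{supp}A\cup\operatorname{supp}B$, so by counting it meets $\operatorname{supp}A$. It therefore suffices to show that $A=B$ when $\langle A,B\rangle$ is a $p$-group.

Take a Sylow $p$-subgroup of $S_n$ containing $A$ and $B$. It contains $r=\lfloor n/p\rfloor$ disjoint $p$-cycles $\gamma_1,\dots,\gamma_r$ and permutes their supports, with kernel $\langle\gamma_1,\dots,\gamma_r\rangle$. An element outside the kernel moves at least $p^2>2p$ points. So $A$ and $B$ lie in the kernel. If both are generated by $p$-cycles, they are equal.

Otherwise, after renumbering and replacing the $\gamma_i$ by powers, we may assume by symmetry that $A=\langle\gamma_1\gamma_2\rangle$. Then $G\cap\langle\gamma_1,\gamma_2\rangle=A$. So if $B\ne A$, we may assume that $B$ is generated by $h=\gamma_2\gamma_3$. By (b), some $t\in F_A$ inverts $\gamma_1\gamma_2$. It inverts $\gamma_2$ and commutes with $\gamma_3$. Hence
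$$\gamma_2^2=h\,(t^{-1}ht)^{-1}\in G.$$
As $p$ is odd, $\gamma_2\in G$. This contradicts the assumption that $A$ is basic. ∎

We need the following classical result, in a slightly weakened form.

**Theorem 5.3 (Jordan, Manning; see [Wi, Theorems 13.9 and 13.10]).** *Let $p\ge5$, and consider a primitive group of degree $m$ that does not contain $A_m$. If it contains a $p$-cycle, then $m\le p+2$. If it contains a double $p$-cycle, then $m\le2p+3$.*

An element of order $p$ that moves a block of size $b$ moves at least $pb$ points. So a transitive group generated by $p$-cycles is primitive. Thus for $p\ge5$:

> $(*)$ A transitive group of degree at least $p+3$ that is generated by $p$-cycles is the alternating group.

**Proposition 5.4.** *Let $N\triangleleft G$ be generated by the groups $F_A$, as $A$ runs over the basic subgroups. Then $N$ contains $G_{(p)}$ with index prime to $p$. If $p\le3$, then $N=N_{rr}$. If $p\ge5$, then $N$ has a $p$-standard subgroup of index prime to $p$.*

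*Proof.* If $p=2$, then $F_A=A$ for all $A$, and the claims are clear. Assume that $p$ is odd.

Form a graph on the basic subgroups by joining two of them when their supports meet. For a connected component $\mathcal C$, let $\Omega$ be the union of the supports of its members, and put
$$D=\langle A:A\in\mathcal C\rangle,\qquad\widehat D=\langle F_A:A\in\mathcal C\rangle.$$
Both groups have support $\Omega$, and different components have disjoint supports. So $G_{(p)}$ is the direct product of the groups $D$, and $N$ is the direct product of the groups $\widehat D$.

Fix a component $\mathcal C$ and a member $A$. The component consists of all basic subgroups supported in $\Omega$, so $D\triangleleft\widehat D$. By lemma 5.2, $\mathcal C$ is a single $D$-conjugacy class. Therefore $\widehat D=DF_A$, and $[\widehat D:D]$ divides $p-1$. This proves the first claim.

If $p=3$, then lemma 5.1 shows that each $F_A$ is $A_3$, $S_3$ or a diagonal $S_3$. So $N=N_{rr}$.

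Now let $p\ge5$. We must find a subgroup of $\widehat D$ of index prime to $p$ that has one of the types (I)–(IV). If $p^2\nmid|D|$, then $F_A$ or its subgroup of index two will do, by lemma 5.1 and (b). So assume that $p^2$ divides $|D|$. Since $\mathcal C$ is a single class, every $D$-orbit in $\Omega$ meets $\operatorname{supp}A$.

*Case 1: $A$ is generated by a $p$-cycle.* Then $D$ is transitive on $\Omega$, and $|\Omega|\ge2p$ because $p^2$ divides $|D|$. By $(*)$, $D$ has type (I).

In the remaining cases $A$ is generated by a double $p$-cycle, and $D$ has at most two orbits in $\Omega$. Moreover $D$ contains no $p$-cycle, since one would generate a member of $\mathcal C$ not conjugate to $A$.

*Case 2: $D$ has two orbits $\Omega_1,\Omega_2$.* Say $m=|\Omega_1|\ge|\Omega_2|$. Each member of $\mathcal C$ has one cycle in each orbit. If $m<2p$, then $D$ contains a Sylow $p$-subgroup of $\operatorname{Sym}\Omega_1\times\operatorname{Sym}\Omega_2$, and hence a $p$-cycle. So $m\ge2p$, and by $(*)$, $D$ induces $A_m$ on $\Omega_1$.

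The kernel of the action on $\Omega_2$ is a normal subgroup of this $A_m$ containing no $p$-cycle, so it is trivial. Thus $D$ embeds in $\operatorname{Alt}\Omega_2$ and maps onto $\operatorname{Alt}\Omega_1$. Hence $|\Omega_2|=m$ and both maps are isomorphisms. As $m>6$, every automorphism of $A_m$ comes from $S_m$. We may therefore identify $\Omega_1$ with $\Omega_2$ so that $D$ is the diagonal $A_m$.

The group $\widehat D=DF_A$ preserves both orbits. If $(t_1,t_2)\in\widehat D$, then $t_1$ and $t_2$ induce the same automorphism of $A_m$, so $t_1=t_2$. Finally, $F_A$ contains an element acting on $\Omega_1$ as a $(p-1)$-cycle, which is odd. So $\widehat D$ has type (II).

*Case 3: $D$ is transitive on $\Omega$.* If $|\Omega|<3p$, then $D$ contains a Sylow $p$-subgroup of $\operatorname{Sym}\Omega$, and hence a $p$-cycle. So $|\Omega|\ge3p>2p+3$, and theorem 5.3 shows that $D$ is imprimitive.

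In any nontrivial block system, some member of $\mathcal C$ moves a block, and hence every member does. So the blocks have size two, and each member of $\mathcal C$ is supported on $p$ blocks, which it permutes cyclically. Fix such a system, with $m$ blocks. The kernel of the action on blocks is a 2-group, so $p^2\mid m!$ and $m\ge2p$. By $(*)$, $D$ induces $A_m$ on the blocks.

Let $z$ be the involution exchanging the two points of every block. It centralizes $D$. The centralizer of $D$ in $\operatorname{Sym}\Omega$ is semiregular, and its orbits form a block system for $D$. It is intransitive, because it preserves $\operatorname{supp}A$. So its orbits have size two, and it equals $\langle z\rangle$. Since $\widehat D$ normalizes $D$, it commutes with $z$. Thus $\widehat D\subset S_2\wr S_m$.

Choose $B\in\mathcal C$ whose support shares exactly one block with that of $A$. This is possible because $A_m$ is transitive on $p$-subsets. Let $\Sigma$ be the union of one nontrivial orbit of $A$ and the nontrivial orbit of $B$ that meets it. Then $|\Sigma|=2p-1$ and $\Sigma\cap z\Sigma=\varnothing$.

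The group $\langle F_A,B\rangle$ has support $\Sigma\cup z\Sigma$, preserves $\Sigma$, and commutes with $z$. On $\Sigma$ it induces a group containing $A_{2p-1}$, by $(*)$, and also a $(p-1)$-cycle. So it is a diagonal $S_{2p-1}$. In particular, $\widehat D$ contains a double transposition exchanging two blocks.

Number the blocks. Conjugating by $D$, we find for each $i<m$ a double transposition $s_i\in\widehat D$ exchanging blocks $i$ and $i+1$. Pick $a_1$ in the first block and set $a_{i+1}=s_i(a_i)$. Then
$$s_i=(a_i\;\;a_{i+1})(za_i\;\;za_{i+1}).$$
So the $s_i$ generate a group of type (II). Its index in $\widehat D$ divides $2^m$. ∎

## 6. When the invariant ring is Cohen-Macaulay

### 6.1. Permutation groups

*Proof of theorem 2.3.* By corollary 3.5, statement 1 says that $G$ is $p$-good.

$1\Rightarrow2$. Proposition 4.5(1) gives (b), so we may form the group $N$ of proposition 5.4. It is $p$-good, by theorem 4.1 if $p\le3$, and by lemmas 4.4 and 3.6 if $p\ge5$. Proposition 4.5(2) then gives $p\nmid[G:N]$. Since also $p\nmid[N:G_{(p)}]$, we have (a).

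$2\Rightarrow3$. By (b), proposition 5.4 applies, and by (a), $p\nmid[G:N]$. If $p\le3$, then $N\subset G_{rr}$, so $p\nmid[G:G_{rr}]$. If $p\ge5$, the $p$-standard subgroup of $N$ has index prime to $p$ in $G$.

$3\Rightarrow1$. The subgroup named in statement 3 is $p$-good, by theorem 4.1 or lemma 4.4. So is $G$, by lemma 3.6. ∎

### 6.2. Normal affine monoids over $\mathbb Z$

The "only if" argument below follows the pattern of Lange's study of homology manifolds [La2]. As in [Lo], integrality is what excludes the binary icosahedral group.

*Proof of theorem 2.6.* Orbit sums of monomials form a basis of the invariants over any coefficient ring. Hence $\mathbb Z[M]^G/(p)=\mathbb F_p[M]^G$. The ring $\mathbb Z[M]^G$ is a finitely generated domain of characteristic zero, so each maximal ideal contains a prime number, which is a nonzerodivisor. By corollary 3.5, the ring is therefore Cohen-Macaulay if and only if $G$ is $p$-good for every $p$. Theorem 4.1 now gives the "if" direction.

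Suppose that $G$ is $p$-good for every $p$, but that $N=G_{rr}\ne G$. Let $\Gamma=G_v$ be minimal among the stabilizers not contained in $N$. Put $K=N_v$ and $Q=\Gamma/K\ne1$, and define $W$ and $c$ as in lemma 4.3. We have $c\ge3$, since otherwise $\Gamma\subset N$.

For $0\ne w\in W$ and small $\varepsilon>0$, the group $\Gamma_w=G_{v+\varepsilon w}$ is a stabilizer properly contained in $\Gamma$. Hence $\Gamma_w\subset K$. Lemma 4.3 gives
$$H^i(Q;\mathbb F_p)=0\qquad\text{for all $p$ and all }0<i<c-1.\tag{5}$$
Taking $i=1$ shows that $Q$ is perfect.

The inclusions $\Gamma_w\subset K$ also show that $Q$ acts freely on the $(c-1)$-dimensional complex $Z=S(W)/K$. By theorem 4.1 applied to $N$, this complex has the integral homology of $S^{c-1}$ or of a point. The second is impossible, because $|Q|$ divides $\chi(Z)$. Being perfect, $Q$ acts trivially on $H_{c-1}(Z)=\mathbb Z$. So copies of the chain complex of $Z$ splice into a periodic free resolution of $\mathbb Z$ over $\mathbb ZQ$. Consequently each Sylow subgroup of $Q$ is cyclic or generalized quaternion [Br, VI.9].

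If the Sylow subgroup for the smallest prime dividing $|Q|$ were cyclic, it would have a normal complement, by Burnside's transfer theorem. This is impossible in a perfect group. So the Sylow 2-subgroup of $Q$ is generalized quaternion. By (3), $H^3(Q;\mathbb F_2)\ne0$, and (5) gives $c\le4$.

Now $\Gamma$ is nonsolvable and acts faithfully on $L/L^\Gamma\cong\mathbb Z^c$. By Dade's list of the maximal finite subgroups of $GL_4(\mathbb Z)$ [Da], every nonsolvable finite subgroup of $GL_4(\mathbb Z)$ embeds in $C_2\times S_5$. The only nontrivial perfect quotient of such a group is $A_5$, whose Sylow 2-subgroup is a Klein four-group. This is a contradiction. ∎

## 7. Examples, and other questions

**Example 7.1.** Let $p=2$ and $G=\langle(1234)\rangle$. Every proper stabilizer is trivial or generated by a rotation, while $S^V/G$ is the double suspension of $\mathbb{RP}^2$. By theorem 2.5, $k[\mathbf x]^G$ has depth $3$. The module $H^3_{\mathfrak m}$ is one-dimensional in degrees $-4,-8,-12,\dots$ and zero elsewhere.

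**Example 7.2.** For $G=AGL(1,5)\subset S_5$ we have $[G:G_{rr}]=2$. So Cohen-Macaulayness fails exactly in characteristic $2$, as computed in [CW]. On the other hand, for every $p\ge5$ the group of type (IV) has $G_{rr}=1$, order divisible by $p$, and Cohen-Macaulay invariants in characteristic $p$. Thus the criterion $p\nmid[G:G_{rr}]$ is valid precisely for $p=2$ and $p=3$.

**Example 7.3.** A permutation group acting diagonally on three or more copies of a set contains no $p$-cycle or double $p$-cycle. So its invariants are Cohen-Macaulay only if $p\nmid|G|$. This is the permutation case of Kemper's three-copies conjecture, recorded in [Lo].

**Remark 7.4.** Let $\Delta$ be the barycentric subdivision of the $(n-1)$-simplex. Blum-Smith [BS] asks whether Cohen-Macaulayness of the polynomial invariants forces that of the Stanley-Reisner ring of $\Delta/G$. It does, over each field separately.

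Indeed, $|\Delta|$ is equivariantly homeomorphic to the unit ball of $V_0=\{v\in\mathbb R^n:\sum v_i=0\}$. The quotient $|\Delta|/G$ is contractible. Its local homology vanishes at images of boundary points, and is $\widetilde H_*(S^{V_0}/G_v)$ at the image of an interior point $v$. By the Reisner-Munkres-Duval criterion, as set out in [BS], $k[\Delta/G]$ is Cohen-Macaulay exactly when these groups vanish over $k$ below degree $n-1$. This is the condition that $G$ be $p$-good.

For general lattices, corollary 3.5 is an exact criterion in each characteristic, but we have not turned it into a list of groups. New examples do arise. The 24 units of the Hurwitz quaternions act freely on $S^3$ by left multiplication, so $G_{rr}=1$. The quotient is a mod 2 homology sphere, so the multiplicative invariants of the Hurwitz lattice are Cohen-Macaulay in characteristic $2$.

**Question 7.5.** For a fixed prime $p$, which finite subgroups of $GL_d(\mathbb Z)$ are $p$-good?

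## 8. Appendix: algebraic lemmas

We keep the notation of section 3.2, and write $\check C$ for the Čech complex of $R$ on $\Theta$.

**Lemma 8.1.** *Let $U$ be a finitely generated graded $k[\Theta]$-module, and fix $j$. For all large $s$, the natural map $K(\Theta^s;U)_{-j}\to\check C(\Theta;U)_{-j}$ is a quasi-isomorphism.*

*Proof.* For $U=k[\Theta]$, both complexes have cohomology only in degree $d$. There the map is the inclusion of the span of the monomials $\theta_1^{-a_1}\cdots\theta_d^{-a_d}$ with $1\le a_i\le s$ into the span of those with all $a_i\ge1$. In any fixed degree, this is bijective for large $s$. So the lemma holds for graded free modules. Both complexes are exact functors of $U$, so the general case follows from the five lemma, by induction on projective dimension. ∎

**Lemma 8.2.** *There is a $G$-equivariant isomorphism of graded $R$-modules $H^d(\check C)\cong E\otimes\det$.*

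*Proof.* For a face $\tau$ of $\sigma$, let $R_\tau$ be obtained by inverting the monomials in $\tau$. Let $\operatorname{or}(\tau)$ be the orientation line, over $k$, of the span of $\tau$. The Ishida complex
$$I^t=\bigoplus_{\dim\tau=t}R_\tau\otimes\operatorname{or}(\tau)$$
has the property that $I\otimes_RU$ computes the local cohomology of any $R$-module $U$ at the homogeneous maximal ideal [BH, §6.2]. Written with orientation lines, its differential is canonical, so $G$ acts on it.

The projections from $I\otimes_R\check C$ to $I$ and to $\check C$ are $G$-equivariant. They are quasi-isomorphisms, because inverting an element of positive degree kills local cohomology. So $H^d(\check C)\cong H^d(I)$ equivariantly.

Finally, $I^d=k[L]\otimes\det$. The image of $I^{d-1}$ is spanned by the $x^u$ for which at least one of the linear forms defining the facets of $\sigma$ is nonnegative on $u$. These are exactly the $x^u$ with $u\notin-M^\circ$. ∎
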